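# The standard conjecture of Hodge type for Deligne–Lusztig varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $Z$ be a smooth projective variety of pure dimension $n$ over an algebraically closed field $\mathbf k$, and let $L$ be an ample class. Write $A^j(Z)$ for the complex vector space of cycles of codimension $j$ modulo numerical equivalence. Grothendieck's standard conjecture of Hodge type [Gr] predicts:

$\mathrm{Hdg}(Z,L)$: *if $2j\le n$, $0\ne v\in A^j(Z)$ and $L^{n-2j+1}v=0$, then $(-1)^j\deg(L^{n-2j}v\bar v)>0$.*

In characteristic $p$ few cases are known beyond that of divisors. They include abelian fourfolds [An] and, according to the recent preprint [OA], all abelian varieties.

We study the conjecture in the following situation:

- $\mathbf k$ is an algebraic closure of $\mathbf F_q$, of characteristic $p$;
- $G$ is a simple adjoint group defined over $\mathbf F_q$, with Frobenius map $F$, flag manifold $\mathcal B$, Weyl group $W$ and Coxeter number $h$;
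- $Z$ is the closure $\bar X_w\subset\mathcal B$ of a Deligne–Lusztig variety [DL], or its Bott–Samelson resolution.

Two such families have been treated before. Ito [It] handled the Coxeter variety of $GL_n$ with its invariant polarizations (compare [AHK]). Harashita [Ha] handled the Hermitian hypersurfaces, which are parabolic Deligne–Lusztig varieties.

We treat all types and all $w$. Theorem 6.1 shows, in particular:

*If $p$ is good and $q>h$, then the algebraic classes in the intersection cohomology of every $\bar X_w$ satisfy the Hodge–Riemann relations for the anticanonical class of $\mathcal B$. The standard conjecture of Hodge type holds with this class for every smooth $\bar X_w$, and with a small perturbation of this class for every Bott–Samelson resolution.*

Any other ample class on $\mathcal B$ is allowed once $q$ exceeds an explicit bound. In dimension $4$ every polarization is allowed. We do not prove the conjecture for bad $p$, for $q\le h$, or for arbitrary polarizations in higher dimension.

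Our starting point is Lusztig's basis for the intertwining operators between the cohomologies of two such varieties ([L4], [L5, §6]). It comes from cutting the product according to relative positions of Borel subgroups.

In Section 2 we use this basis to let $q$ become a real variable $t>1$. The resulting algebra is a twisted trace of the Hecke category. Such traces appear in [BPW], [Zh], [Et1], [Et2], and we claim no novelty for the construction.

In Section 3 we let $t\to\infty$, where positivity follows from Hodge theory over $\mathbf C$.

In Section 4 we carry positivity back to $t=q$. The deformation argument follows [CM] and [EW1]. The weak Lefschetz theorem that it needs is read off from Lusztig's basis.

This leaves one sign for each unipotent representation. In Section 5 we determine it, by showing that certain generalized Gelfand–Graev components of the cohomology do not depend on $F$. As an auxiliary result we find that the even cohomology is algebraic, so that homological and numerical equivalence agree. For the principal series this is known from [L4] and [DMR]; see [Ba].

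## Contents

1. Preliminaries.
2. The algebra $\mathcal E$.
3. Large values of $t$.
4. Positivity of the simple $\mathcal E_t$-modules.
5. The sign $\kappa_\rho$.
6. The main theorem.

## 1. Preliminaries

**1.1.** Let $\Gamma=G^F$ and let $\mathbf I\subset W$ be the set of simple reflections. Write $F$ as the product of a split Frobenius map and a pinned automorphism $c$. Let $O(w)\subset\mathcal B^2$ be the set of pairs with $\mathrm{pos}(B,B')=w$.

Let $\lambda$ be a real weight and let $B$ be a Borel subgroup depending on a point of some variety. We write $\lambda(B)$ for the corresponding divisor class, normalized so that strictly dominant weights are ample on $\mathcal B$. Then $(c\lambda)(FB)=q\lambda(B)$, and $\lambda(B')=(w\lambda)(B)$ on $O(w)$. Let $\lambda_0$ be half the sum of the positive roots.

Unless stated otherwise, cohomology has coefficients in $\bar{\mathbf Q}_\ell$, which we identify with $\mathbf C$. Tate twists are ignored.

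**1.2.** A *Lefschetz space of weight $n$* is a finite dimensional graded space $M=\bigoplus M^j$ with a nondegenerate Hermitian form pairing $M^j$ with $M^{n-j}$, and a self-adjoint operator $L$ of degree $1$. An element $v\in M^j$ with $2j\le n$ is *primitive* if $L^{n-2j+1}v=0$. We call $M$ *positive* if
$$(-1)^j\langle v,L^{n-2j}v\rangle>0$$
for every nonzero primitive $v$. This implies the hard Lefschetz property: each $L^{n-2j}:M^j\to M^{n-j}$ is bijective.

Given hard Lefschetz, positivity is a condition on the signatures of the nondegenerate forms $\langle\,\cdot\,,L^{n-2j}\cdot\,\rangle$ on $M^j$. Hence:

(a) *Positivity is an open condition in a continuous family. Over an interval on which hard Lefschetz holds, it holds everywhere or nowhere.*

We also need:

(b) *A tensor product of positive spaces is positive. If $M,M'\ne0$ and $M\otimes M'$ is positive, then $M$ and $M'$ are positive, possibly after changing the signs of both forms.*

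The first assertion is standard. For the second, split $M$ and $M'$ into graded $L$-strings. The tensor product of two strings is a sum of strings centred at the sum of the two centres. So all strings in $M$ have the same centre, which by duality is the middle degree. The same holds for $M'$. If $v,v'$ are primitive then so is $v\otimes v'$, and its norm is a positive multiple of the product of their norms. The assertion follows.

**1.3.** A *word* is a sequence $\mathbf s=(J_1,\dots,J_r)$ of subsets of $\mathbf I$. We identify $s\in\mathbf I$ with $\{s\}$. Let $|\mathbf s|$ be the sum of the lengths of the longest elements of the $W_{J_i}$, and let $\bar{\mathbf s}$ be the reversed word. For each $x\in W$ we fix a reduced expression $\mathbf x$.

A *gallery* of type $\mathbf s$ is a sequence $(B_0,\dots,B_r)$ with $\mathrm{pos}(B_{i-1},B_i)\in W_{J_i}$. Galleries form a smooth projective variety $\mathcal B_{\mathbf s}$, which maps to $\mathcal B^2$ by $(B_0,B_r)$. Put
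$$Z_{\mathbf s}=\{(B_i)\in\mathcal B_{\mathbf s};\ B_r=FB_0\}.$$
Since $dF=0$, this projective variety is smooth of pure dimension $|\mathbf s|$. The variety $Z_{\mathbf w}$ resolves $\bar X_w$.

We shall use the Bruhat decomposition in the following form.

(a) *Let $(B,B')\in O(a)$ and $a'\in aW_J$. The $B''$ with $\mathrm{pos}(B',B'')\in W_J$ and $\mathrm{pos}(B,B'')=a'$ form an affine space, and these spaces form a bundle over $O(a)$. For $J=\{s\}$ the space is a point if $a'<a's$ and a line otherwise.*

So fixing all $\mathrm{pos}(B_0,B_i)$ cuts $\mathcal B_{\mathbf s}$ into *cells*, each an iterated affine bundle over some $O(a)$.

**1.4.** For words $\mathbf u,\mathbf v$ put
$$\mathrm{Hom}(\mathbf u,\mathbf v)=CH_*(\mathcal B_{\mathbf u}\times_{\mathcal B^2}\mathcal B_{\mathbf v}).$$
This is the Chow group of the variety of closed galleries of type $\mathbf u\bar{\mathbf v}$.

Suppose that two types of closed galleries both contain an arc of type $\mathbf v$. We *glue* two cycles along this arc by taking the refined pull-back of their product to the diagonal of $\mathcal B_{\mathbf v}$ and then forgetting the arc. Gluing is associative, by functoriality of refined pull-backs [Fu, Ch. 6]. It gives the composition in a monoidal category whose product is concatenation of words.

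Let $f^\dagger\in\mathrm{Hom}(\mathbf v,\mathbf u)$ be the transpose of $f\in\mathrm{Hom}(\mathbf u,\mathbf v)$. We use two degrees:
$$\delta(f)=\dim\mathcal B_{\mathbf v}-\dim f,\qquad d(f)=2\delta(f)+|\mathbf u|-|\mathbf v|.$$
Both are additive, and $d(f^\dagger)=d(f)$. The classes $\lambda(B_0)$ and $\lambda(B_r)$ commute with all morphisms.

The cells are defined over $\mathbf Z$. Hence the category does not depend on the ground field, and over $\mathbf C$ its morphism groups are Borel–Moore homology groups [Fu, 19.1.11, 20.3]. We claim:

(a) *A morphism supported over a closed $G$-stable subset $Y\subset\mathcal B^2$ is a sum of morphisms factoring through words $\mathbf y$ with $O(y)\subset Y$.*

Let $O(y)$ be open in $Y$. Over $O(y)$ the fibre product is paved by fibre products of cells. Its Chow group is therefore spanned by products of classes from the two factors. Since $\mathcal B_{\mathbf y}\to\mathcal B^2$ is an isomorphism over $O(y)$, such a product is the restriction of a composition $\mathbf u\to\mathbf y\to\mathbf v$. Subtract these compositions and use induction on $Y$.

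**1.5.** Now take real coefficients and adjoin direct summands. We obtain the category of direct images to $\mathcal B^2_{\mathbf C}$ of the constant sheaves on the $\mathcal B_{\mathbf u}$, with all Ext groups as morphisms [CG, 8.6]. It is the category of Soergel bimodules modulo the $W$-invariants of positive degree [So], and $\dagger$ is the adjoint for the intersection forms.

Let $b_x$ be the intersection complex of $\overline{O(x)}$. It is cut out of $\mathbf x$ by a rational idempotent of degree $0$ fixed by $\dagger$, and we put $|b_x|=l(x)$.

For an object $P$, let $H_x(P)$ be the quotient of $\mathrm{Hom}(b_x,P)$ by the span of all $fg$ with $g:b_x\to b_y$ and $d(g)>0$. We grade it by $\delta$. Let $(f,f')$ be the coefficient of the identity in $f'^\dagger f$. We shall use three known results.

(a) (Decomposition theorem.) *$\mathrm{Hom}(b_x,b_y)$ vanishes for $d<0$. For $d=0$ it is $\mathbf R$ if $x=y$ and zero otherwise. Homogeneous lifts $f_a:b_{x_a}\to P$ of bases of the $H_x(P)$ identify $P$ with $\bigoplus_a b_{x_a}$.*

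(b) (Relative Hodge–Riemann relations: [Sa, 5.3.1]; see also [CM].) *Let $P$ be a product of words and of objects $b_y$. Let $\eta=\sum\lambda_i(B_i)$ with strictly dominant $\lambda_i$, where $B_i$ runs over the junctions of the factors and the interior terms of the words. Then $(H_x(P),\eta)$ is positive of weight $|P|-l(x)$.*

Classes at the two ends of $P$ act as zero on $H_x(P)$, so they may be added to $\eta$.

(c) ([Wi, 7.14], in the form given in [EW2].) *Let $\mu$ be strictly dominant. There are morphisms $\partial_a:b_x\to b_{y_a}$, with $y_a<x$ and $d(\partial_a)=1$, which form the first differential of the minimal Rouquier complex of $x$ and satisfy*
$$\mu(B_r)-(x\mu)(B_0)=\sum_a(-1)^{\delta(\partial_a)}\partial_a^\dagger\partial_a .$$

The signs express that the target is "positively polarized" in the language of those papers.

Let $\mathbf x_i$ be $\mathbf x$ with its $i$-th letter removed. Let $\iota_i:\mathbf x\to\mathbf x_i$ be restriction to the divisor $B_{i-1}=B_i$. By definition, the Rouquier complex is homotopy equivalent to a complex whose first differential is $(\iota_i)$. So for any graded linear functor $V$ to vector spaces we have a graded isomorphism
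$$\bigcap_a\ker V(\partial_a)\cong\bigcap_i\ker V(\iota_i).\tag{d}$$

## 2. The algebra $\mathcal E$

**2.1.** Let $t$ be an indeterminate. Put $\Pi(t)=\prod_{w\in W}\det(t-wc)$, the determinants being taken on the weight space, and
$$\mathcal O=\mathbf Z[\,|W|^{-1},t,t^{-1},\Pi(t)^{-1}].$$

Fix words $\mathbf s,\mathbf s'$ and let $\Phi$ be the functor $\mathbf u\mapsto\mathbf s\cdot c\mathbf u\cdot\bar{\mathbf s}'$. An element of $\mathrm{Hom}(\mathbf u,\Phi\mathbf u)$ is a cycle on the variety of quadrilaterals formed by:

- a gallery $z=(B_0,\dots,B_r)$ of type $\mathbf s$;
- a gallery $z'=(B'_0,\dots,B'_{r'})$ of type $\mathbf s'$;
- a gallery $\gamma$ of type $\mathbf u$ from $B_0$ to $B'_0$;
- a gallery $\gamma_1$ of type $c\mathbf u$ from $B_r$ to $B'_{r'}$.

We call $\mathbf u$ the *rung*. Let $\mathcal E(\mathbf s,\mathbf s')$ be the quotient of $\bigoplus_{\mathbf u}\mathcal O\otimes\mathrm{Hom}(\mathbf u,\Phi\mathbf u)$ by the relations
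$$\Phi(g)f=t^{\delta(g)}fg\qquad(g:\mathbf u\to\mathbf v,\ \ f:\mathbf v\to\Phi\mathbf u).\tag{a}$$
It is graded by $\delta$.

Gluing along $z'$ concatenates rungs and defines an associative product $\mathcal E(\mathbf s,\mathbf s')\times\mathcal E(\mathbf s',\mathbf s'')\to\mathcal E(\mathbf s,\mathbf s'')$. Reading the rungs backwards defines an anti-involution $*$.

The empty rung gives maps $\mathrm{Hom}(\mathbf s',\mathbf s)\to\mathcal E(\mathbf s,\mathbf s')$, which respect composition and take $\dagger$ to $*$. Applying (a) to the empty rung, we find in $\mathcal E(\mathbf s,\mathbf s)$
$$(c\lambda)(B_r)=t\,\lambda(B_0).\tag{b}$$

All of this depends only on the root datum and on $c$.

**2.2.** For $f\in\mathrm{Hom}(\mathbf u,\Phi\mathbf u)$, take the refined pull-back of $f$ to the graph $\gamma_1=F\gamma$ and push it forward to $Z_{\mathbf s}\times Z_{\mathbf s'}$. The result $\mathrm{cl}(f)$ is a $\Gamma$-invariant cycle class of codimension $\delta(f)$. We claim:

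(a) *For $t=q$, the map $\mathrm{cl}$ factors through $\mathcal E(\mathbf s,\mathbf s')$. It takes products to compositions of correspondences and $*$ to transposition.*

Take $f,g$ as in 2.1(a). We may assume that $g$ is a subvariety defined over $\mathbf F_p$. By the projection formula, $\mathrm{cl}(fg)$ and $\mathrm{cl}(\Phi(g)f)$ are obtained by intersecting $f$, over $\mathcal B_{c\mathbf u}\times\mathcal B_{\mathbf v}$, with $(F\times1)_*g$ and with $(1\times F)^*cg$ respectively. These two cycles are multiples of one subvariety. Their images under $1\times F$ are $q^{\dim g}cg$ and $q^{\dim\mathcal B_{\mathbf v}}cg$. So their ratio is $q^{\delta(g)}$, as required.

Next take two quadrilaterals to be multiplied. Their sides $(\gamma,z',\gamma_1)$ and $(\gamma',\tilde z',\gamma'_1)$ range over a smooth variety. Both $\mathrm{cl}(ff')$ and $\mathrm{cl}(f)\circ\mathrm{cl}(f')$ come from the refined pull-back of $f\times f'$ to the smooth subvariety
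$$z'=\tilde z',\qquad\gamma_1=F\gamma,\qquad\gamma'_1=F\gamma'.$$
The two constructions impose these conditions in different orders, and every step is transversal because $dF=0$. So the results agree. The assertion about $*$ is clear.

**2.3.** We recall the partition of [L5, 6.1]. To a pair $(z,z')$ attach the sequence
$$\mathbf a=\big(\mathrm{pos}(B_0,B'_0),\dots,\mathrm{pos}(B_0,B'_{r'}),\mathrm{pos}(B_1,B'_{r'}),\dots,\mathrm{pos}(B_r,B'_{r'})\big).$$
Let $\mathcal A$ be the set of the sequences so obtained which begin with some $x$ and end with $cx$. For $\mathbf a\in\mathcal A$ let $\mathcal Q_{\mathbf a}\subset\mathcal B_{\mathbf s}\times\mathcal B_{\mathbf s'}$ be the corresponding locus. By 1.3(a) it is an iterated affine bundle over $O(x)$, of rank $N_{\mathbf a}$ say. We order $\mathcal A$ lexicographically, using a total order on $W$ that refines the length.

Among the quadrilaterals with rung $\mathbf x$, consider the open set where the ends of $\gamma$ and $\gamma_1$ are in positions $x$ and $cx$. It is the union of the $\mathcal Q_{\mathbf a}$ with first term $x$. Let $f_{\mathbf a}\in\mathcal E(\mathbf s,\mathbf s')$ be the class of the closure of $\mathcal Q_{\mathbf a}$. Its degree is $|\mathbf s|+|\mathbf s'|-N_{\mathbf a}$. We claim:

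(a) *The $f_{\mathbf a}$ span $\mathcal E(\mathbf s,\mathbf s')$ over $\mathcal O$.*

Apply 1.4(a) to the identity of a rung and use 2.1(a). This shows that the rungs $\mathbf x$ suffice. We argue by induction on $l(x)$.

Consider a cycle supported where the ends of $\gamma$ are in position $<x$. By 1.4(a) it is a sum of terms $fg$ with $g:\mathbf x\to\mathbf y$ and $y<x$. Next consider a cycle supported where the ends of $\gamma_1$ are in position $<cx$. Regarding it as a morphism $\bar{\mathbf s}\mathbf x\mathbf s'\to c\mathbf x$, we see that it is a sum of terms $\Phi(g)f$ with $g:\mathbf y\to\mathbf x$ and $y<x$. In both cases 2.1(a) shortens the rung.

What remains is filtered by quotients of the modules
$$\mathcal O\otimes CH^*(\mathcal Q_{\mathbf a})=\mathcal O\otimes CH^*(\mathcal B).$$
These rings are generated by the classes $\lambda(B_0)$. On $\mathcal Q_{\mathbf a}$ we have $\lambda(B_r)=(w\lambda)(B_0)$ for some $w\in W$ depending on $\mathbf a$. So 2.1(b) shows that the classes $((t-wc)\lambda)(B_0)$ act as zero on the quotient. Since $\det(t-wc)$ is a unit, only the fundamental class survives, and (a) follows.

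**Proposition 2.4.** *The $f_{\mathbf a}$ form an $\mathcal O$-basis of $\mathcal E(\mathbf s,\mathbf s')$. Let $\Lambda=\bar{\mathbf Q}_\ell$, or let $\Lambda=\mathbf F_\ell$ with $\ell\nmid|\Gamma||W|$. Then $\mathrm{cl}$ induces an isomorphism*
$$\mathcal E(\mathbf s,\mathbf s')\otimes_{t\mapsto q}\Lambda\ \cong\ \mathrm{Hom}_\Gamma\big(H^*(Z_{\mathbf s'},\Lambda),H^*(Z_{\mathbf s},\Lambda)\big).$$

The pieces $S_{\mathbf a}=\mathcal Q_{\mathbf a}\cap(Z_{\mathbf s}\times Z_{\mathbf s'})$ partition the product, and their initial unions are closed. The map $\mathcal Q_{\mathbf a}\to O(cx)$ is smooth, so $\mathcal Q_{\mathbf a}$ is transversal to the graph of $F$. Hence $S_{\mathbf a}$ is smooth, and $\mathrm{cl}(f_{\mathbf a})$ equals $[\bar S_{\mathbf a}]$ plus a cycle on earlier pieces.

Lusztig's key observation [L5, 6.12] is that $H^*(S_{\mathbf a},\Lambda)^\Gamma=\Lambda$. Here is a proof which covers $\mathbf F_\ell$.

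Write $O(x)=G/D$, with $D$ connected solvable and with maximal torus $T$. Write $\mathcal Q_{\mathbf a}=G\times^D\mathbf A$, where $\mathbf A$ is an affine space with a $D$-map $\phi:\mathbf A\to G/F(D)$. By Lang's theorem $[\Gamma\backslash S_{\mathbf a}]=[\Sigma/D]$, where
$$\Sigma=\{(g,y)\in G\times\mathbf A;\ \phi(y)=gF(D)\},\qquad b\cdot(g,y)=(bgF(b)^{-1},by)\quad(b\in D).$$
Up to affine bundles, $[\Sigma/D]$ is a $T$-torsor over $BT$. Its Chern classes are the images of the characters under a map of the form $q-wc$. The determinant of this map is the order of a finite torus in $\Gamma$, so it is invertible in $\Lambda$. Hence the torsor has the cohomology of a point.

It follows that the $\mathrm{cl}(f_{\mathbf a})$ form a basis of $H^*(Z_{\mathbf s}\times Z_{\mathbf s'},\Lambda)^\Gamma$. With 2.3(a), the Künneth formula and Poincaré duality, this gives the isomorphism. A linear relation among the $f_{\mathbf a}$ would have coefficients vanishing at every prime power, so it is trivial. $\square$

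**2.5.** Fix a finite set of words containing all the $\mathbf x$. It will be enlarged whenever necessary. Let $\mathcal E=\bigoplus\mathcal E(\mathbf s,\mathbf s')$, summed over this set. For real $t>1$ let $\mathcal E_t$ be the corresponding complex algebra, with $*$ extended antilinearly. We claim:

(a) *$\mathcal E_t$ is semisimple for every real $t>1$.*

Let $\Delta\in\mathcal O$ be the discriminant of the trace form of $\mathcal E$. Suppose that $\ell$ is large and $\ell\nmid q\Pi(q)$. Then $\ell\nmid|\Gamma|$. By 2.4 and Maschke's theorem, $\mathcal E\otimes\mathbf F_\ell$ is semisimple of dimension less than $\ell$. So $\Delta(q)\ne0$ in $\mathbf F_\ell$.

Suppose that $\Delta$ is divisible by a nonconstant irreducible polynomial $\Delta_1\in\mathbf Z[t]$ prime to $t\Pi$. This polynomial has a root modulo infinitely many primes $\ell$, and for large $\ell$ that root is not a root of $t\Pi$. By Dirichlet's theorem the root is represented by a prime $q$. This contradicts the previous paragraph. So all zeros of $\Delta$ are zeros of $t\Pi$, which gives (a).

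**2.6.** Assume that all letters of $\mathbf s,\mathbf s'$ are simple reflections, and define $\mathbf s_i,\iota_i$ as in 1.5. We claim:

(a) *Every element of $\mathcal E(\mathbf s,\mathbf s')$ of degree greater than $(r+r')/2$ lies in*
$$\sum_i\iota_i^\dagger\,\mathcal E(\mathbf s_i,\mathbf s')+\sum_i\mathcal E(\mathbf s,\mathbf s'_i)\,\iota_i .$$

Each step of a sequence $\mathbf a$ takes place in a coset with two elements. If some step stays at the shorter element, then two consecutive Borel subgroups coincide on $\mathcal Q_{\mathbf a}$, by 1.3(a). In that case $f_{\mathbf a}$ lies in the displayed sum.

Otherwise every step which does not go down contributes $1$ to $N_{\mathbf a}$. There are as many steps up as down, since $l(x)=l(cx)$. So $N_{\mathbf a}\ge(r+r')/2$, and $f_{\mathbf a}$ has degree at most $(r+r')/2$. This gives (a).

## 3. Large values of $t$

**3.1.** Let $\mathrm{ev}:\mathbf s'\bar{\mathbf s}'\to\emptyset$ be the class of the diagonal. For $f\in\mathcal E(\mathbf s',\mathbf s')$ with rung $\mathbf u$ put
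$$\tau(f)=\mathrm{Tr}\big(g\mapsto t^{-\delta(g)}\,\mathrm{ev}\circ\Phi(g)\circ f\ \big|\ \mathrm{Hom}(\mathbf u,\emptyset)\big).$$
Cyclicity of the trace shows that $\tau$ respects 2.1(a). Reading all galleries backwards shows that $\tau(f^*)=\tau(f)$.

So $\langle f,f'\rangle=\tau(f'^*f)$ is a Hermitian form on $\mathcal E_t(\mathbf s,\mathbf s')$, and it satisfies $\langle af,f'\rangle=\langle f,a^*f'\rangle$.

Let $f,f'$ be real, with rungs $\mathbf u,\mathbf u'$. The groups $\mathrm{Hom}(\bar{\mathbf u}'\mathbf u,\emptyset)$ and $\mathrm{Hom}(\mathbf u,\mathbf u')$ coincide, with $\delta$ shifted by $|\mathbf u'|$. Associativity of gluing therefore gives
$$\langle f,f'\rangle=\mathrm{Tr}\big(g\mapsto t^{|\mathbf u'|-\delta(g)}f'^\dagger\,\Phi(g)\,f\ \big|\ \mathrm{Hom}(\mathbf u,\mathbf u')\big).\tag{a}$$
The classes $\lambda(B_i)$ and $\lambda(B'_j)$ commute with $\Phi(g)$, so they are self-adjoint.

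**3.2.** A *polarized object* $(P,\eta_P)$ is either a word with $\eta_P=\sum_{i=1}^r\lambda_i(B_i)$, or some $b_y$ with $\eta_P=\lambda(B_r)$. The weights are strictly dominant and independent of $t$. We claim:

(a) *Let $P,P'$ be polarized objects. For large $t$, the space $\mathcal E_t(P,P')$ with the operator $f\mapsto\eta_Pf+f\eta_{P'}$ is positive of weight $|P|+|P'|$.*

Let $M=\bigoplus_x\mathrm{Hom}(b_x,\Phi b_x)\otimes\mathbf C$. For $f$ in the summand $x$, let $[f]$ be $t^{-l(x)/2}$ times its class in $\mathcal E_t(P,P')$. These elements span, by 1.5(a).

For $g:b_x\to b_y$, relation 2.1(a) becomes
$$[fg]=t^{-d(g)/2}[\Phi(g)f].\tag{b}$$
For real $f,f'$ in the summands $x,x'$, formula 3.1(a) becomes
$$\langle[f],[f']\rangle=\mathrm{Tr}\big(g\mapsto t^{-d(g)/2}f'^\dagger\Phi(g)f\ \big|\ \mathrm{Hom}(b_x,b_{x'})\big).\tag{c}$$

Write $M=H\oplus R$, where $R$ is spanned by the $fg$ with $d(g)>0$, and $H$ is a graded complement. Thus $H\cong\bigoplus_xH_x(\Phi b_x)\otimes\mathbf C$.

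Choose a basis of $R$ made of such products. By (b) there are graded maps $\sigma_t:R\to M$, tending to $0$, with $[v]=[\sigma_tv]$. For large $t$ we have $M=H\oplus(1-\sigma_t)R$. So $H$ maps onto $\mathcal E_t(P,P')$, and the projection $M\to H$ along $(1-\sigma_t)R$ tends to the projection along $R$.

By (c) and 1.5(a), the form on $H$ tends to the orthogonal sum of the forms on the $H_x(\Phi b_x)$. This limit is nondegenerate, so $H\cong\mathcal E_t(P,P')$ for large $t$. The operator on $H$ tends to that of 1.5(b) for the products $P\,b_{cx}\bar P'$. The limit is thus positive, and (a) follows from 1.2(a).

**3.3.** A simple $\mathcal E_t$-module $V=\bigoplus_{\mathbf s}V(\mathbf s)$ has a grading, unique up to shift, in which elements of degree $\delta$ in $\mathcal E_t(\mathbf s,\mathbf s')$ raise degrees by $\delta-|\mathbf s'|$. Call a Hermitian form on $V$ *invariant* if $\langle av,v'\rangle=\langle v,a^*v'\rangle$.

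A nonzero invariant form exists if $*$ preserves the block of $V$, and it is then unique up to a real scalar. By uniqueness it is homogeneous: for some $n$ it pairs $V^j(\mathbf s)$ with $V^{n+|\mathbf s|-j}(\mathbf s)$.

Fix a finite list of polarized objects which includes all $(b_x,\lambda_0(B_r))$. We claim:

(a) *For large $t$, every simple module $V$ has an invariant form for which $(V(P),\eta_P)$ is positive for all $P$ in the list.*

Choose $P'$ in the list with $V(P')\ne0$. The block of $V$ cuts out of $\mathcal E_t(P,P')$ a direct summand $V(P)\otimes V(P')^\vee$, compatibly with the grading and the operator. By 3.2(a) this summand is positive. In particular the form is nonzero on it when $P=P'$, so $*$ preserves the block.

By invariance, the form on the summand is the tensor product of an invariant form on $V$ and a form on $V(P')^\vee$ independent of $P$. Now (a) follows from 1.2(b).

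**3.4.** By 2.5(a), the $\mathcal E_t$ form a continuous family of semisimple graded algebras over $(1,\infty)$. Central idempotents, and primitive idempotents of degree $0$, can be continued along the interval. So the graded simple modules lie in continuous families $V_t$, and $*$ preserves every block for every $t$.

The invariant forms on $V_t$ make up a real line depending continuously on $t$. We choose a continuous nonzero section which has the sign given by 3.3(a) for large $t$, and call it the *normalized form*. It is unique up to a positive factor once the grading is chosen.

## 4. Positivity of the simple $\mathcal E_t$-modules

**4.1.** Let $V=V_t$, with its normalized form, and let the $\partial_a$ be as in 1.5(c). We claim:

(a) *If $v\in V(b_x)$ lies below the middle degree and all $\partial_av$ vanish, then $v=0$.*

Let $C=V(\mathbf x)/\sum_i\iota_i^\dagger V(\mathbf x_i)$. The form identifies the block of $V$ in $\mathcal E_t(\mathbf x,\mathbf x)$ with $V(\mathbf x)\otimes\overline{V(\mathbf x)}$, and middle degrees correspond. By 2.6(a), $C\otimes\bar C$ vanishes above the middle degree. Hence so does $C$. By duality, $\bigcap_i\ker V(\iota_i)$ vanishes below the middle degree. Now apply 1.5(d).

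**Proposition 4.2.** *Let $\lambda$ be strictly dominant, and let $t>1$ satisfy*
$$(t-1)\langle\lambda,\check\alpha\rangle>\langle\lambda,\check\beta\rangle\quad\text{for all positive roots }\alpha,\beta.\tag{a}$$
*Then $(V_t(b_x),\lambda(B_0))$ is positive for every $x\in W$.*

Condition (a) defines an interval $(t_0,\infty)$. We prove the assertion on this whole interval, by induction on $l(x)$. For large $t$ it holds by 3.3(a) and 2.1(b). By 1.2(a) it is therefore enough to prove hard Lefschetz for $L=\lambda(B_0)$. Put
$$\mu=\sum_{k\ge0}t^{-k-1}(cx)^kc\lambda,\qquad\text{so that}\qquad tc^{-1}\mu-x\mu=\lambda .$$
For a positive root $\alpha$ we have
$$t\langle\mu,\check\alpha\rangle\ \ge\ \min_{\beta>0}\langle\lambda,\check\beta\rangle-\frac1{t-1}\max_{\beta>0}\langle\lambda,\check\beta\rangle\ >\ 0 .$$
So $\mu$ is strictly dominant. By 2.1(b) and 1.5(c), on $V_t(b_x)$ we have
$$L=\mu(B_r)-(x\mu)(B_0)=\sum_a(-1)^{\delta(\partial_a)}\partial_a^\dagger\partial_a .$$

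Let $v\in V_t^j(b_x)$ with $k=n+l(x)-2j\ge1$, and suppose that $L^kv=0$. Then $\partial_av$ has degree $j_a=j+\delta(\partial_a)$, and $n+l(y_a)-2j_a=k-1$. Since $L$ commutes with $\partial_a$, the element $\partial_av$ is primitive. Moreover
$$0=(-1)^j\langle v,L^kv\rangle=\sum_a(-1)^{j_a}\langle\partial_av,L^{k-1}\partial_av\rangle .$$
By induction all $\partial_av$ vanish, so $v=0$ by 4.1(a). $\square$

**4.3.** For a word $\mathbf s$ put $\eta=\sum_{i=0}^{r-1}\lambda_0(B_i)$. We claim:

(a) *Under 4.2(a), the space $(V_t(\mathbf s),\lambda(B_0)+\varepsilon\eta)$ is positive for all small $\varepsilon>0$.*

Choose $f_a:b_{x_a}\to\mathbf s$ as in 1.5(a). Use the maps $\varepsilon^{d(f_a)/2}f_a$ to identify $V_t(\mathbf s)$ with $\bigoplus_xH_x(\mathbf s)\otimes V_t(b_x)$.

The matrix entries of the form and of $\varepsilon\eta$ are then morphisms $g$ between objects $b_x$, multiplied by $\varepsilon^{d(g)/2}$. The operator $\lambda(B_0)$ is unchanged. As $\varepsilon\to0$ we therefore obtain the orthogonal sum of the tensor products
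$$(H_x(\mathbf s),\eta)\otimes(V_t(b_x),\lambda(B_0)).$$
This is positive by 1.5(b), 4.2 and 1.2(b). So (a) follows from 1.2(a).

## 5. The sign $\kappa_\rho$

**5.1.** In this section $p$ is good and $q>h$. Then $\lambda_0$ satisfies 4.2(a) at $t=q$. We polarize $Z_{\mathbf s}$ by $L=\lambda_0(B_0)+\varepsilon\eta$, with $\varepsilon$ small.

By 2.4 the simple $\mathcal E_q$-modules are
$$V_\rho(\mathbf s)=\mathrm{Hom}_\Gamma(\rho,H^*(Z_{\mathbf s})),$$
where $\rho$ runs over the unipotent representations of $\Gamma$. Simplicity implies that $\rho$ occurs only in even degrees or only in odd degrees (compare [L5, 6.16]). We call $\rho$ *even* or *odd* accordingly.

Write $A^*(Z_{\mathbf s})=\bigoplus_\rho\rho\otimes A_\rho(\mathbf s)$. The module $A_\rho$ is a subquotient of $V_\rho$, so it is $0$ or $V_\rho$. The summands are orthogonal for the form $\deg(v\bar v')$. On each of them this form is the product of a positive definite form on $\rho$ and an invariant form on $A_\rho$.

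Put $\kappa_\rho=0$ if $A_\rho=0$. Otherwise let $\kappa_\rho=\pm1$ be the sign of this invariant form relative to the normalized one. By 4.3(a), the $\rho$-part of $(A^*(Z_{\mathbf s}),L)$ becomes positive when its form is multiplied by $\kappa_\rho$.

**Proposition 5.2.** *If $\rho$ is even, then $\kappa_\rho=1$.*

The proof occupies the rest of this section. We use induction on the rank, for all $q>h$ at once.

Suppose that $\rho$ lies in the Harish-Chandra series of a cuspidal representation $\rho_0$ of a proper Levi subgroup. The adjoint group of this subgroup is simple or trivial. Let $\mathbf s$ be a word in its Weyl group. Then $Z_{\mathbf s}$ is a disjoint union of copies of the corresponding variety of the Levi subgroup, and $A^*(Z_{\mathbf s})$ is obtained by Harish-Chandra induction. So $\rho_0$ is even and $\kappa_\rho=\kappa_{\rho_0}=1$.

We may therefore assume that $\rho$ is cuspidal. Untwisted groups of type $A$ have no such $\rho$. In type $E_7$ both cuspidal unipotent representations are odd, since they occur in degree $7$ for the Coxeter variety [L1]. Unitary groups are treated in 5.8, and the other types in 5.5–5.7.

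**5.3.** Let $\xi$ be an $F$-stable Dynkin cocharacter of a nilpotent class, and let $\mathfrak g=\bigoplus\mathfrak g_i$ be the grading it defines. Let $G_0$ be its centralizer, and for $i>0$ let $U_i$ be the unipotent group with Lie algebra $\mathfrak g_{\ge i}$.

Let $e$ be an $F$-fixed element of the dense $G_0$-orbit in $\mathfrak g_{-2}$. Pairing with $e$ gives a $U_1$-invariant homomorphism $\psi:U_2\to\mathfrak g_2\to\mathbf k$. Fix a nontrivial character $\vartheta$ of $\mathbf F_p$, and define a character of $U_2^F$ by
$$\theta=\vartheta\circ\mathrm{Tr}_{\mathbf F_q/\mathbf F_p}\circ\psi .$$
A subscript $\theta$ denotes the eigenspace. Inducing $\theta$ to $\Gamma$ gives a multiple of Kawanaka's generalized Gelfand–Graev representation.

Assume that $G$ is not of type $A$ or $E_7$. Its cuspidal unipotent representations lie in one family. Let $E$ be the special representation of $W$ in that family, let $R_E$ be its almost character, and take $\xi$ for the corresponding special class. We use the following known facts.

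(a) ([L2], [Ca, Ch. 13].) *The class is even. It is not distinguished in types $B,C,D,E_6$. In the other types it is $G_2(a_1)$, $F_4(a_3)$ or $E_8(a_7)$. We have $E\cong E\otimes\mathrm{sgn}$, and $\langle\rho,R_E\rangle\ne0$ for every cuspidal unipotent $\rho$.*

In types $B,C,D$ the Jordan types are $(1^2,3^2,\dots,(2k-1)^2,2k+1)$, $(2^2,4^2,\dots,(2k)^2)$ and $(1^2,3^2,\dots,(2k-1)^2)$. In type $E_6$ the class is $D_4(a_1)$.

(b) ([L3, 11.2], and [Ta] for all good $p$.) *For each cuspidal unipotent $\rho$ there is an $e$ with $\rho_\theta\ne0$.*

(c) ([Ka]; see [Ge, §3].) *In types $G_2,F_4,E_8$ the $G_0^F$-orbits of the elements $e$ are indexed by the conjugacy classes $a$ of $S=S_3,S_4,S_5$. Each cuspidal unipotent $\rho$ has a label $(a,\chi)$, with $\chi$ a linear character of $Z_S(a)$, and $\langle\rho,R_E\rangle=|Z_S(a)|^{-1}$. The dimension of $\rho_\theta$ is $1$ for the orbit $a$ and $0$ for the other orbits. Exactly one cuspidal unipotent $\rho$ has $a=1$.*

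**5.4.** Here $G$ may have any type. Let $Q$ be a parabolic subgroup containing the image of $\xi$, and let $o\in G/Q$ be the base point. Assume that $e$ is a Richardson element for $Q$, that $Z_G(e)\subset Q$, and that $U_1o$ is open. Then $Q$ is the only one of its conjugates whose nilradical contains $e$.

Let $\mathcal G$ be a smooth projective $G$-variety with equivariant maps $\pi_0:\mathcal G\to G/Q$ and $\pi_1:\mathcal G\to G/FQ$. Put
$$Z=\{\gamma\in\mathcal G;\ \pi_1\gamma=F\pi_0\gamma\},\qquad Z^0=Z\cap\pi_0^{-1}(U_1o).$$
The variety $Z$ is smooth and projective. We claim:

(a) *The maps $H_c^*(Z^0)_\theta\to H^*(Z)_\theta\to H^*(Z^0)_\theta$ are isomorphisms.*

Let $y\in G/Q$ lie outside $U_1o$. It is $U_1$-conjugate to a $\xi$-fixed point $y_0\ne o$. The nilradical at $y_0$ does not contain $e$. So $\psi$ is a nonzero linear form on the degree $2$ part of the parabolic subalgebra at $y_0$. Hence the Artin–Schreier sheaf of $\pm\psi$ has no cohomology with compact support on the stabilizer of $y$ in $U_2$. The same holds for the stabilizer of $Fy$.

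The map $(\gamma,u)\mapsto(u^{-1}\gamma,u^{-1}F(u))$ makes $(Z-Z^0)\times U_2$ a $U_2^F$-torsor over
$$\{(\gamma,u);\ \pi_0\gamma\notin U_1o,\ \ \pi_1\gamma=uF\pi_0\gamma\}.$$
Up to a shift, $H_c^*(Z-Z^0)_\theta$ is thus the cohomology with compact support of this variety, with coefficients in the Artin–Schreier sheaf of $\pm\psi(u)$. Each nonempty fibre over a point $\gamma$ is a coset of one of the stabilizers above. So this cohomology vanishes, and the first map in (a) is bijective. The second is dual to the first map for $\bar\theta$. This gives (a).

Every cycle on $Z^0$ extends to $Z$, so we deduce:

(b) *$A^*(Z)_\theta$ is the quotient of $(CH^*(Z^0)\otimes\mathbf C)_\theta$ by the radical of a Hermitian form defined on $Z^0$ alone. The form lifts the class of $v$ to $H_c^*(Z^0)_\theta$ and pairs it with the class of $\bar v$.*

Pull-back along a finite étale covering multiplies such a form by the degree of the covering.

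**5.5.** Return to the situation of 5.3(a). Here $U_1=U_2$. The $F$-stable parabolic subgroup $Q$ with Lie algebra $\mathfrak g_{\le0}$ satisfies the assumptions of 5.4. Let $J$ be its type.

For a word $\mathbf s=\mathbf s_0J$ take $\mathcal G=\mathcal B_{\mathbf s_0}$, with $\pi_0,\pi_1$ given by the two ends of the gallery. Then $Z=Z_{\mathbf s}$. Put
$$\nu(\mathbf s)=\sum_{\rho\text{ even},\ \kappa_\rho\ne1}\dim\rho_\theta\cdot\dim V_\rho(\mathbf s).$$
We claim:

(a) *$\nu(\mathbf s)$ does not change when $F$ is replaced by a power, or when $e$ is replaced by another rational point of its $G_0$-orbit.*

A point of $Z^0$ can be written uniquely as $u\gamma$, with $u\in U_2$, $\pi_0\gamma=o$ and $\pi_1\gamma=u^{-1}F(u)o$. Hence the quotient of $Z^0$ by $\ker\theta$ is
$$Y_e=\{(\gamma,u,z)\in\mathcal G\times U_2\times\mathbf k;\ \ \pi_0\gamma=o,\ \ \pi_1\gamma=uo,\ \ z^p-z=\psi(u)\}.$$
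This variety does not involve $F$. The line bundles on $\mathcal B$ are $U_2$-equivariant, so $L|_{Z^0}$ is pulled back from a class on $Y_e$ which does not involve $F$ either. An element $g\in G_0$ identifies $Y_e$ with $Y_{ge}$.

By 5.4, the Lefschetz space $A^*(Z_{\mathbf s})_\theta$, with its form taken up to a positive factor, is therefore independent of the choices. So is the number $\dim H^{\mathrm{ev}}(Z_{\mathbf s})_\theta$.

By 5.1 this Lefschetz space is the sum of a part with $\kappa_\rho=1$ and a part with $\kappa_\rho=-1$. The dimension of the first part is determined by the signatures on the primitive subspaces. Subtracting it from $\dim H^{\mathrm{ev}}(Z_{\mathbf s})_\theta$ gives $\nu(\mathbf s)$, and (a) follows.

Extend the Deligne–Lusztig characters $w\mapsto R_w$ linearly to $\mathbf C[W]$. The Euler characteristic of $Z_{\mathbf s}$ is $R_{m(\mathbf s)}$, where $m(\mathbf s)=\prod_i\sum_{w\in W_{J_i}}w$ ([DL], [DMR]). So for even $\rho$,
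$$\dim V_\rho(\mathbf s)=\langle\rho,R_{m(\mathbf s)}\rangle.$$
As $\mathbf s_0$ varies, the $m(\mathbf s_0J)$ span $\mathbf C[W]m(J)$. The representation $E$ is the Springer representation of the Richardson class of $Q$, so it contains the sign character of $W_J$. By 5.3(a) it also contains the trivial character. Hence:

(b) *$R_E$ is a linear combination of the $R_{m(\mathbf s)}$ with $\mathbf s$ ending in $J$.*

**5.6.** Let $G$ be of type $B$, $C$, $D$ or $E_6$, possibly twisted. Since $e$ is not distinguished, it is fixed by a one dimensional torus $T_1\subset G_0$.

Replace $F$ by a power for which $T_1$ is split and contains a rational point $g$ with $Z_G(g)=Z_G(T_1)$. The action of $g$ on $Y_e$ extends to the connected group $T_1$. So $g$ acts trivially on $H^*(Z_{\mathbf s})_\theta$.

The group $Z_G(g)$ is a proper split Levi subgroup, and every element of $gU_2^F$ has semisimple part conjugate to $g$. So every cuspidal character vanishes on $gU_2^F$. If $\rho$ is cuspidal, the trace of $g$ on $\rho_\theta$ is therefore $0$.

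It follows that no cuspidal $\rho$ contributes to $H^*(Z_{\mathbf s})_\theta$. By the non-cuspidal case of 5.2 we get $\nu(\mathbf s)=0$.

By 5.5(a), $\nu(\mathbf s)=0$ also for the original $F$ and for every $e$. Let $\rho$ be even and cuspidal. By 5.3(a), 5.3(b) and 5.5(b), there are $e$ and $\mathbf s$ with $\rho_\theta\ne0$ and $V_\rho(\mathbf s)\ne0$. So $\kappa_\rho=1$.

**5.7.** Let $G$ be of type $G_2$, $F_4$ or $E_8$. Let $n_a$ be the number of even cuspidal $\rho$ with a label $(a,\chi)$ and with $\kappa_\rho\ne1$. Only cuspidal representations contribute to $\nu$. So 5.5(a), 5.5(b) and 5.3(c) show that
$$n_a/|Z_S(a)|$$
is independent of $a$.

For $a=1$ this number is at most $1/|S|$. For $a\ne1$ it is either $0$ or greater than $1/|S|$, since $S$ has trivial centre. Hence all $n_a$ vanish.

**5.8.** Finally let $G$ be unitary. We may replace it by $GL_n$ with its unitary Frobenius map. A cuspidal unipotent $\rho$ exists only for $n=k(k+1)/2$, and it corresponds to the self-conjugate partition $\omega=(k,k-1,\dots,1)$.

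Split the Hermitian space into orthogonal summands of dimensions $j=1,\dots,k$. On the $j$-th summand let $\xi$ have weights $j-1,j-3,\dots,1-j$. Let a second cocharacter $\sigma$ have weight $1$ there if $j$ is even, and weight $0$ if $j$ is odd. Then $F$ preserves the $\xi$-grading of $\mathfrak g$ and reverses the $\sigma$-grading.

Let $Q$ be the parabolic subgroup on which $\xi+\sigma\le0$. Its Levi blocks have sizes $\omega$, so $e$ is a Richardson element for $Q$. Centralizers in $GL_n$ are connected, so $Z_G(e)\subset Q$. Also $U_1o$ is open. Thus 5.4 applies.

The groups $N=Q\cap U_1$ and $N'=FQ\cap U_1$ are vector groups, exchanged by $F$. They give a decomposition of $\mathfrak g_1$ into two Lagrangian subspaces for the form $\psi([\ ,\ ])$. Let $m=\dim N$.

Both $Q$ and $FQ$ contain the parabolic subgroup on which $\xi\le0$. So the orbit $\mathcal G$ of $(o,Fo)$ is closed, and we apply 5.4 to it. The variety $Z$ has dimension $m$.

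For $u\in U_1$, the pair $(o,uFo)$ lies in $\mathcal G$ exactly when $u\in NN'$. Indeed, $uFo$ must lie in the $\xi$-attracting cell of $Fo$ in $Q\cdot Fo$, and this cell is $N\cdot Fo$. Write the points of $U_1o$ as $uy\,o$ with $u\in U_2$ and $y\in N'$. We find
$$Z^0=\{(u,y)\in U_2\times N';\ \ u^{-1}F(u)=yF(y)y^{-1}F(y)^{-1}\}.$$

The value of $\psi$ on this commutator has the form $\sum a_{ij}y_iy_j^q$, with $(a_{ij})$ invertible. By Lang's theorem we may choose coordinates in which it is $\sum y_i^{q+1}$. So $Z^0/\ker\theta$ is the hypersurface
$$z^p-z=y_1^{q+1}+\dots+y_m^{q+1}.$$
It has a finite étale covering by the $m$-th power of the curve $z^p-z=y^{q+1}$. Let $C$ be the smooth completion of this curve; it has one point at infinity. By 5.4(a),
$$H^*(Z)_\theta\cong H^1(C)_\vartheta^{\otimes m},\qquad\dim H^1(C)_\vartheta=q.\tag{a}$$

Let $J$ be the type of $Q$ and let $\mathbf s=(J,cJ)$. There is a bundle $\pi:Z_{\mathbf s}\to Z$ whose fibres are products of flag manifolds. By the Leray–Hirsch theorem, $\pi^*H^m(Z)_\theta$ is the part of lowest degree in $H^*(Z_{\mathbf s})_\theta$, and it is primitive.

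Suppose that the unipotent representation indexed by a partition $\mu$ contributes to $H^*(Z_{\mathbf s})_\theta$. The Euler characteristic formula in 5.5 shows that the corresponding representation of $W$ has a nonzero $W_J$-fixed vector. So $\mu\ge\omega$. Its wave front set is the conjugate partition $\mu'$, so $\mu'\ge\omega$ ([L3], [Ta]). Hence $\mu=\omega$. Thus only $\rho$ contributes, and $\rho$ has the parity of $m$.

Assume that $m$ is even. Choose $\zeta$ with $\zeta^{q+1}=-1$. Let $v_0$ be the $(\vartheta,\vartheta)$-component of the graph of the automorphism $(y,z)\mapsto(\zeta y,-z)$ of $C$. By the Lefschetz formula, $\deg(v_0\bar v_0)=-q$.

By 5.4(b), the product of $m/2$ copies of $v_0$ gives a class $v\in A^{m/2}(Z)_\theta$ with $(-1)^{m/2}\deg(v\bar v)>0$. The class $\pi^*v$ is primitive, and the projection formula gives
$$(-1)^{m/2}\deg\big(L^{|\mathbf s|-m}\,\pi^*v\;\pi^*\bar v\big)>0.$$
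So $\kappa_\rho=1$. The proof of Proposition 5.2 is complete. $\square$

## 6. The main theorem

The map $\mathcal B\to[G\backslash\mathcal B^2]$, $B\mapsto(B,FB)$, is smooth by Lang's theorem. So the idempotent defining $b_w$ gives an algebraic correspondence on $Z_{\mathbf w}$ whose image in cohomology is $IH^*(\bar X_w)$. Let $IA^*(\bar X_w)$ be its image in $A^*(Z_{\mathbf w})$. If $\bar X_w$ is smooth, we take the idempotent to be push-forward followed by pull-back, and then $IA^*(\bar X_w)=A^*(\bar X_w)$.

**Theorem 6.1.** *Let $p$ be good for $G$ and let $q>h$. Let $\lambda$ be a strictly dominant weight such that*
$$(q-1)\langle\lambda,\check\alpha\rangle>\langle\lambda,\check\beta\rangle\quad\text{for all positive roots }\alpha,\beta;$$
*for example, $\lambda=2\lambda_0$.*

(a) *For every $w\in W$, the space $(IA^*(\bar X_w),\lambda)$ is positive. In particular $\mathrm{Hdg}(\bar X_w,\lambda)$ holds whenever $\bar X_w$ is smooth.*

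(b) *For every word $\mathbf s$, the statement $\mathrm{Hdg}(Z_{\mathbf s},\lambda(B_0)+\varepsilon\eta)$ holds for all small rational $\varepsilon>0$.*

(c) *If $|\mathbf s|$ is even, the intersection form on cycles of middle dimension in $Z_{\mathbf s}$ has signature $\sum_j(-1)^j\dim H^{2j}(Z_{\mathbf s})$. If $|\mathbf s|=4$, then $\mathrm{Hdg}(Z_{\mathbf s},L)$ holds for every ample class $L$.*

(d) *Fix $\mathbf s$ and strictly dominant weights $\lambda_1,\dots,\lambda_r$. Then $\mathrm{Hdg}(Z_{\mathbf s},\sum_{i=1}^r\lambda_i(B_i))$ holds once $q$ exceeds a bound depending only on these data, the root datum and $c$.*

*These statements also hold with homological equivalence in place of numerical equivalence.*

By 5.2 we have
$$A^*(Z_{\mathbf s})=\bigoplus_{\rho\text{ even}}\rho\otimes V_\rho(\mathbf s).$$
On each summand the intersection form is the product of a positive definite form on $\rho$ and the normalized form on $V_\rho$. Thus (a), (b) and (d) follow from 4.2, 4.3(a) and 3.3(a) respectively.

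The same equality gives $\dim A^j(Z_{\mathbf s})=\dim H^{2j}(Z_{\mathbf s})$. So the even cohomology is algebraic and the two equivalence relations agree.

The signature formula in (c) follows from (b) and the Lefschetz decomposition. Now let $|\mathbf s|=4$ and let $L$ be any ample class. Deligne's hard Lefschetz theorem applies to $A^*(Z_{\mathbf s})$. Positivity in codimensions $0$ and $1$ holds by ampleness and the Hodge index theorem for divisors. The signature formula then forces positivity on the primitive classes of codimension $2$. $\square$

## Index of Notation

1.1. $\Gamma,\mathbf I,c,O(w),\lambda(B),\lambda_0$

1.3. $|\mathbf s|,\bar{\mathbf s},\mathbf x,\mathcal B_{\mathbf s},Z_{\mathbf s}$

1.4. $\dagger,\delta,d$

1.5. $b_x,H_x(P),\partial_a,\iota_i$

2.1. $\mathcal O,\Phi,\mathcal E(\mathbf s,\mathbf s'),*$

2.3. $\mathcal Q_{\mathbf a},N_{\mathbf a},f_{\mathbf a}$

2.5. $\mathcal E_t$

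3.4. $V_t$

4.3. $\eta$

5.1. $V_\rho,\kappa_\rho$

5.3. $\xi,U_i,e,\psi,\theta,E$

5.5. $\nu(\mathbf s),Y_e$
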